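\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\tD}{\widetilde{\mathcal D}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\uu}{\mathsf u}
\newcommand{\sA}{\mathsf A}
\newcommand{\tw}{^{(1)}}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
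\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Rdim}{\operatorname{Rdim}}
\newcommand{\pf}{\smallskip\noindent\emph{Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\title[Resolutions of the diagonal for flag varieties]
{Singular localization, resolutions of the diagonal and Orlov's conjecture for flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{BMR2} Bezrukavnikov, Mirkovi\'c and Rumynin described singular
blocks of a semisimple Lie algebra in characteristic $p$ by coherent
sheaves supported on partial flag varieties. Here their description is
used in the opposite direction, to obtain results on sheaves from
results on modules.

We show that for every flag variety $G/P$, in characteristic zero or in
large characteristic, the diagonal has a resolution of length
$\dim G/P$ by direct sums of exterior products of homogeneous vector
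bundles. This extends the resolutions of Beilinson and Kapranov to all
types. It implies Orlov's conjecture on the Rouquier dimension for all
projective homogeneous varieties in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{\bf Introduction}

This paper applies the singular localization theorem of \cite{BMR2} to
the derived category of a flag variety. In the first chapter we study a
family of baby Verma modules parametrized by $\PP=G/P$. In the second
chapter the radical layers of this family are assembled into a
resolution of the diagonal of $\PP$. The third chapter carries the
resolution to characteristic zero and computes the dimension of
$\Db(\PP)$.

Let us state the problem. The \emph{Rouquier dimension} $\Rdim X$ of a
variety $X$ is the least $d$ for which there is an object
$\cG\in\Db(X)$ with the following property: every object is a direct
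summand of one which is built, using $d$ cones, from finite sums of
shifts of $\cG$. For $X$ smooth and projective, Rouquier
\cite[Section 7]{Ro} proved that
$$
\dim X\le \Rdim X\le 2\dim X .
$$
Orlov \cite{Or} conjectured that the first inequality is always an
equality, and proved this for curves. The conjecture is also known for
del Pezzo surfaces and some other varieties with a suitable tilting
object \cite{BF}, for some blow-ups of projective spaces \cite{Pi}, and
for toric varieties \cite{FH,HHL}.

The model case is the projective space, where the equality follows from
Beilinson's resolution of the diagonal \cite{Be}. Kapranov \cite{Kap}
found such resolutions for flag varieties of type $A$ and for quadrics.
Extending his work to the other homogeneous spaces has been a
long-standing problem, see \cite{Bo,KP}. The strongest general result
that we know is due to Samokhin and van der Kallen \cite{SvK}, who
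construct a full exceptional collection on every $G/P$. The bound on
$\Rdim$ given by the length of such a collection is
$\operatorname{rk}K_0(G/P)-1$, which is usually far above $2\dim G/P$.
We know of no earlier proof of Orlov's conjecture for general $G/P$.

Our main result is Theorem \ref{main}. Let $G$ be simply connected and
semisimple, over an algebraically closed field whose characteristic is
zero or large, and let $n=\dim\PP$. Then there is a $G$-equivariant
exact sequence on $\PP\times\PP$
$$
0\to Q_n\to\cdots\to Q_1\to Q_0\to\OO_\Delta\to 0,
$$
in which each $Q_j$ is a finite direct sum of exterior products of
equivariant vector bundles. It follows that $\Rdim \PP=n$, and the same
holds for all twisted forms of $\PP$ in characteristic zero (Corollary
\ref{orlov}). We also get a version of Hilbert's syzygy theorem on
$\PP$ (Corollary \ref{syzygy}).

The proof takes place in characteristic $p$. We choose a central
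character whose singularity is of type $\PP$. Singular localization
turns the points of $\PP$ into baby Verma modules with this central
character, so the modules attached to two distinct points have no
$\Ext$ between them. For large $p$ the block is positively graded
\cite{Ri}, and these modules live in the degrees $0,\dots,n$. Therefore
the degree zero part of the bar complex computing their $\Ext$ groups
has length at most $n$. As the two points vary we get a complex of
vector bundles on $\PP\times\PP$ which is exact away from the diagonal.
Its length does not exceed the codimension of the diagonal, and this
forces it to be a resolution. The size of the complex is bounded
independently of $p$, which lets us pass to characteristic zero.

\subsubsection{}
Several of the ideas come from elsewhere. The proposal to look for
distinguished bundles on $G/P$ among the Loewy layers of Frobenius
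direct images is due to Kaneda and his collaborators
\cite{HKR,KY,Kan}, who carried it out in special cases. Frobenius direct
images also underlie the toric resolutions of \cite{HHL}. Bimodule
resolutions were used to resolve diagonals by King \cite{Ki}. Comparing
the length of a complex with the codimension of its support is familiar
from \cite{BKR}.

We do not prove Orlov's conjecture beyond homogeneous varieties. We
also do not treat small characteristic, because we rely on consequences
of Lusztig's character formula. Our bundles are not claimed to form a
strong exceptional collection.

\subsubsection*{Notation}
We write $\Db(X)$ for the bounded derived category of coherent sheaves,
$X\tw$ for the Frobenius twist and $\Fr:X\to X\tw$ for the Frobenius
map. The dual of a vector space or a vector bundle $E$ is $E^*$. The
word \emph{large} refers to a lower bound depending only on the root
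system. A number, or a set of weights, is \emph{bounded} if it admits a
bound depending only on the root system, and so not on $p$.

\section{\bf Baby Verma modules over a partial flag variety}

In this chapter $\kk$ is algebraically closed of large characteristic
$p$. We construct a family of modules $Z_x$, $x\in\PP\tw$, and prove
three things about it. The modules have Loewy length at most $n+1$, they
admit gradings, and their $\Ext$ groups are those expected of points.
Only the last statement uses localization.

\subsection{Restricted representations}

\subsubsection{The group and the weight}
Let $G$ be a simply connected semisimple group over $\kk$. Fix a maximal
torus, a Borel subgroup and a parabolic subgroup $T\subset B\subset P$,
and let $L\supset T$ be the Levi factor of $P$. The Lie algebras are
$\fg,\ft,\fb,\fp,\fl$. The set $\Phi^+$ of positive roots consists of
the roots of $\fb$. The Weyl group $W$ acts on weights by
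$w\bullet\nu=w(\nu+\rho)-\rho$.

Let $J$ be the set of simple roots of $L$, let $W_J$ be its Weyl group,
and let $r$ be the length of the longest element $w_J\in W_J$. Then
$\PP=G/P$ has dimension $n=|\Phi^+|-r$. Let $\omega_J$ be the sum of the
fundamental weights indexed by $J$, and put
$$
\mu=-\omega_J .
$$
The weight $\mu$ lies in the closure of the fundamental alcove. The
stabilizer of its image in $\ft^*$ under the dot action is $W_J$.

\subsubsection{Modules and translation}\label{modules}
We refer to \cite[II.9, II.11]{Ja} for the facts in this paragraph and
the next. Let $U=U(\fg)$, and let $\uu=\uu(\fg)$ be the restricted
enveloping algebra. It is the quotient of $U$ by the augmentation ideal
of the Frobenius center. For a weight $\nu$ we have the Verma module and
the baby Verma module
$$
M(\nu)=U\otimes_{U(\fb)}\kk_\nu,\qquad
Z(\nu)=\uu\otimes_{\uu(\fb)}\kk_\nu=\uu\otimes_UM(\nu).
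$$
Both are graded by the weights of $T$, and $Z(\nu)$ has a simple head.
Let $\sA$ be the direct factor of $\uu$ on which the Harish-Chandra
center has the generalized character given by $\mu$. We denote its
radical by $\fr$ and its simple modules by $L_i$, $i\in I$. There are at
most $|W|$ of them, and we regard each as a $G$-module with restricted
highest weight.

Let $\Theta$ be the translation functor from $0$ to $\mu$. It tensors a
module with the simple $G$-module of extremal weight $\mu$, and then
takes the summand with the generalized central character of $\mu$. It is
exact, and it takes a simple $\uu$-module in the block of $0$ to a
simple module or to zero. For $w\in W$ there is an isomorphism
$\Theta M(w\bullet 0)\cong M(w\bullet\mu)$ preserving weights. The
Frobenius center acts trivially on $G$-modules, so $\Theta$ commutes
with $\uu\otimes_U-$. In particular
$\Theta Z(w\bullet0)\cong Z(w\bullet\mu)$.

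\subsubsection{Consequences of Lusztig's character formula}\label{known}
Lusztig's character formula holds for large $p$ by \cite{AJS}, combined
with the work of Kazhdan--Lusztig, Lusztig and Kashiwara--Tanisaki. We
use it only through the following published results.

\medskip\noindent{\bf Theorem.}
{\em Let $p$ be large.

(a) \cite{AJS} The composition lengths of the modules $Z(w\bullet0)$,
$w\in W$, are bounded.

(b) \cite{AK} The module $Z(0)$ has Loewy length $|\Phi^+|+1$.

(c) \cite{Ri} Every block of $\uu$ has a Koszul grading. In particular,
there is a grading $\sA=\bigoplus_{d\ge0}\sA_d$ such that $\sA_0$ is
semisimple and $\sA$ is generated by $\sA_0$ and $\sA_1$.}
\medskip

A grading as in (c) satisfies $\fr^d=\sA_{\ge d}$. So it identifies
$\sA$ with
$$
\Lambda=\bigoplus_{d\geq 0}\Lambda_d,\qquad \Lambda_d=\fr^d/\fr^{d+1}.
$$
We call such a grading \emph{tight}. The group $G$ acts on $\sA$ and
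$\Lambda$ by conjugation, but we do not assume that it preserves a tight
grading.

\subsection{Loewy length and gradings}

Part (a) of the next lemma also follows from the work of Abe and Kaneda
\cite{AbK}. We include a short derivation from the regular case.

\subsubsection{\bf Lemma}\label{loewy}
{\em (a) We have $\fr^{n+1}Z(\mu)=0$.

(b) The composition lengths of $Z(\mu)$ and of the indecomposable
projective $\sA$-modules are bounded.}

\pf
(a) Choose a chain $1=y_0,y_1,\dots,y_r=w_J$ in $W_J$ with
$y_i=s_{\alpha_i}y_{i-1}$ of length $i$, where $\alpha_i\in J$. The
number $m_i=\langle y_{i-1}\rho,\check\alpha_i\rangle$ is positive.
Applying the $m_i$-th power of a root vector of weight $-\alpha_i$ to
the highest vector gives an injective map
$$
M(y_i\bullet0)\to M(y_{i-1}\bullet 0)
$$
which preserves weights. Let $\iota:M(w_J\bullet0)\to M(0)$ be the
composition of these maps. Since $w_J\bullet\mu=\mu$, the map
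$\Theta\iota$ is an injective endomorphism of $M(\mu)$ preserving
weights. So it is an isomorphism.

Now apply $\uu\otimes_U-$, and let $N\subset Z(0)$ be the image of
$Z(w_J\bullet0)$. By the above, $\Theta N=\Theta Z(0)\cong Z(\mu)$. Each
of the maps $Z(y_i\bullet0)\to Z(y_{i-1}\bullet0)$ misses the highest
vector, and therefore lands in the radical. Hence $N$ lies in the $r$-th
term of the radical series of $Z(0)$. By Theorem \ref{known}(b), the
Loewy length of $N$ is at most $|\Phi^+|+1-r=n+1$. The functor $\Theta$
is exact and takes semisimple modules to semisimple modules, so the same
bound holds for $\Theta N$.

(b) Let $c$ be the bound in Theorem \ref{known}(a). Applying $\Theta$
shows that the modules $Z(w\bullet\mu)$ have length at most $c$. These
are all the baby Verma modules over $\sA$. By reciprocity, the
projective cover of $L_i$ has a filtration by them, in which each one
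occurs as often as it contains $L_i$. So the length of this cover is at
most $|W|c^2$.
\epf

\subsubsection{\bf Lemma}\label{grading}
{\em (a) The algebra $\sA$ has a tight grading which is stable under $T$.

(b) For any such grading, $Z(\mu)$ has a structure of a graded
$\sA$-module generated in degree zero. In particular
$\fr^aZ(\mu)=Z(\mu)_{\ge a}$.}

\pf
(a) Let $\operatorname{Aut}\sA$ be the reduced group of algebra
automorphisms. The homomorphism $\gr$ from it to the group of graded
automorphisms of $\Lambda$ has a unipotent kernel $K$. A tight grading
is a cocharacter $\delta$ of $\operatorname{Aut}\sA$, and $\gr\delta$ is
central. So the images of $T$ and $\delta$ under $\gr$ generate a torus.
Let $H$ be the identity component of its reduced preimage. The group $H$
is connected and solvable, and its unipotent radical lies in $K$.
Therefore some element of $K$ conjugates $\delta$ into a maximal torus
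of $H$ containing the image of $T$. The conjugate grading is tight and
$T$-stable.

(b) We have $\sA_0\cong\prod_i\End(L_i)$ compatibly with $T$. Let
$e\in\sA_0$ be the projector onto the highest weight line in the head of
$Z(\mu)$. It is a primitive $T$-invariant idempotent, and it fixes the
highest vector $v\in Z(\mu)$. Since $\ft$ commutes with $e$, the algebra
$\uu(\ft)e$ is a commutative semisimple subalgebra of the local algebra
$e\sA e$. So $\ft$ acts on $e$ by a character, which must be $\mu$.

Let $Z'$ be the quotient of $\sA e$ by the submodule generated by all
its $T$-weight spaces whose weights are not $\le0$. This submodule is
homogeneous, because the two gradings commute. Thus $Z'$ is graded and
generated in degree zero. The map $e\mapsto v$ gives a surjection
$Z'\to Z(\mu)$. On the other hand, $\fb$ acts on the generator of $Z'$
by the character $\mu$, so $Z'$ is a quotient of $Z(\mu)$. Hence
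$Z'\cong Z(\mu)$.
\epf

\subsection{The family and its localization}

\subsubsection{The bundle $\cZ$}\label{family}
Let $S$ be the simple $P$-module with highest weight $(p-1)\omega_J$.
It restricts to the Steinberg module of the derived group of $L$. So it
has dimension $p^r$, and it is isomorphic to
$\uu(\fp)\otimes_{\uu(\fb)}\kk_\mu$ over $\fp$. Let $\cS$ be the
associated vector bundle on $\PP$, and set
$$
\cZ=(\Fr_*\cS^*)^* .
$$
This is a $G$-equivariant vector bundle of rank $p^{n+r}$ on $\PP\tw$.
The Frobenius kernel acts trivially on $\PP\tw$, so $\uu$ acts on $\cZ$
by $\OO$-linear maps. We write $Z_x$ for the fiber at a closed point
$x$. The fiber at the base point is
$\uu\otimes_{\uu(\fp)}S\cong Z(\mu)$, and the other fibers are its
twists by elements of $G$. Thus $\cZ$ is a family of $\sA$-modules.

\subsubsection{Singular localization}\label{localization}
We recall what is needed from \cite[Sections 1.2--1.5]{BMR2}; the case
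of a regular central character is in \cite{BMR1}. Let $R_P$ be the
unipotent radical of $P$, and let $\varpi:G/R_P\to\PP$ be the natural
$L$-torsor. Let $\tD$ be the sheaf of $L$-invariants in the direct image
of the crystalline differential operators on $G/R_P$. Locally it is
$\mathcal D_\PP\otimes U(\fl)$. Put
$$
\widetilde\fg^*=\{(x,\chi)\in\PP\times\fg^*\mid
\chi\text{ vanishes on the nilradical of }\fp_x\}.
$$
The center of $\tD$ is generated by the functions on
$(\widetilde\fg^*)\tw$ and by $U(\fl)^L=\OO(\ft^*/W_J)$.

Suppose that $\lambda\in\ft^*$ is integral and has stabilizer $W_J$.
Consider the formal neighborhood of $\PP\tw\times\{\lambda\}$ in the
spectrum of the center. It is identified with the formal neighborhood of
the zero section $\PP\tw\subset(\widetilde\fg^*)\tw$. On it $\tD$ is a
split Azumaya algebra of degree $p^{n+r}$. Let $\cM$ be a splitting
bundle. By \cite[Theorem 1.5.1]{BMR2}, the functor
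$$
\gamma(\cF)=\mathrm R\Gamma(\cM\otimes\cF)
$$
is an equivalence between two bounded derived categories. The first is
that of coherent sheaves on $(\widetilde\fg^*)\tw$ supported
set-theoretically on $\PP\tw$. The second is that of finitely generated
$U$-modules with generalized Harish-Chandra character $\lambda$ and
generalized Frobenius character $0$. The functor is linear over the
Frobenius center $\OO((\fg^*)\tw)$. The $\Ext$ groups in these two
categories agree with those in the categories of all sheaves and of all
$U$-modules \cite[1.4.1]{BMR2}.

\subsubsection{\bf Proposition}\label{points}
{\em (a) If $x\ne y$, then $\Ext^j_\uu(Z_x,Z_y)=0$ for all $j$.

(b) We have $\End_\uu(Z_x)=\kk$. The Kodaira--Spencer map
$$
T_x\PP\tw\to\Ext^1_\uu(Z_x,Z_x)
$$
of the family $\cZ$ is an isomorphism.}

\pf
It is enough to prove the same claims for the dual family
$\cZ^*=\Fr_*\cS^*$. The sheaf $\cS^*=(\varpi_*\OO\otimes S^*)^L$ is a
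module over $\tD$. Locally it is the tensor product of the
$\mathcal D_\PP$-module $\OO_\PP$ with a simple restricted $\fl$-module.
So the center acts on it through $\PP\tw\times\{\lambda\}$ for some
integral $\lambda$. The stabilizer of $\lambda$ contains $W_J$, because
$S^*$ is a Steinberg module. It has order $|W_J|$, because $\lambda$
represents the Harish-Chandra character of $Z(\mu)^*$. Hence it equals
$W_J$, and \ref{localization} applies.

The rank of $\cZ^*$ is the degree of the Azumaya algebra. So $\cZ^*$
splits the restriction of $\tD$ to $\PP\tw$, and it differs from
$\cM|_{\PP\tw}$ by a line bundle. Therefore
$\gamma(\cF)\cong\Gamma(\cZ^*\otimes\cF)$ for every sheaf $\cF$ of
finite length on $\PP\tw$. In particular $\gamma(\OO_x)\cong Z_x^*$.

(a) Skyscrapers at distinct points are orthogonal, so
$\Ext^\bullet_U(Z_x^*,Z_y^*)=0$. To pass from $U$ to $\uu$, recall that
$\uu$ is the quotient of $U$ by a central regular sequence spanning
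$\fg\tw$. For $\uu$-modules $M,N$ this gives a spectral sequence
$$
E_2^{ij}=\Ext^i_\uu(M,N)\otimes{\textstyle\bigwedge^j}(\fg\tw)^*
\ \Longrightarrow\ \Ext^{i+j}_U(M,N).
$$
If $i$ is the least degree with $\Ext_\uu^i(M,N)\ne0$, then $E_2^{i,0}$
survives. So the vanishing over $U$ implies the vanishing over $\uu$.

(b) The first claim follows from $\End(\OO_x)=\kk$. The functor $\gamma$
identifies $\Ext^1_U(Z_x^*,Z_x^*)$ with the tangent space to
$(\widetilde\fg^*)\tw$ at $x$. An extension is a $\uu$-module exactly
when it is killed by the ideal of $0\in(\fg^*)\tw$. This means that the
corresponding vector is tangent to the scheme-theoretic fiber over $0$,
and that fiber is $\PP\tw$. For such a vector, the extension is the
first order deformation of $Z_x^*$ given by the family $\cZ^*$.
\epf

\section{\bf The resolution of the diagonal}

We now state the main theorem and prove it in large characteristic. The
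complex is built from the algebra $\Lambda$ and the associated graded of
$\cZ$, so it involves no choices. Tight gradings are used only to
compute its fibers.

\subsection{Statement}

\subsubsection{\bf Theorem}\label{main}
{\em Let $G$ be a simply connected semisimple group over an
algebraically closed field whose characteristic is zero or large. Let
$P\subset G$ be a (reduced) parabolic subgroup, $\PP=G/P$ and
$n=\dim\PP$.

(a) There is a $G$-equivariant exact sequence on $\PP\times\PP$
$$
0\to Q_n\to\cdots\to Q_0\to\OO_\Delta\to0,
\qquad Q_j=\bigoplus_{s\in\Sigma_j}A_s\boxtimes B_s,
$$
where the sets $\Sigma_j$ are finite and $A_s,B_s$ are $G$-equivariant
vector bundles on $\PP$.

(b) In large characteristic it can be chosen so that the cardinalities
of the $\Sigma_j$, the ranks of $A_s$ and $B_s$, and the $T$-weights of
their fibers at the base point are all bounded.}

\medskip
The case of characteristic $p$ is proved in \ref{proofp}. The case of
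characteristic zero is deduced from it in \ref{proof0}.

\subsection{The complex}

In the rest of this chapter the characteristic is large. The pair
$(G\tw,\PP\tw)$ is isomorphic to $(G,\PP)$, since both are defined over
$\mathbb F_p$. So we may construct the resolution on
$\PP\tw\times\PP\tw$.

\subsubsection{Construction}\label{complex}
The subsheaves $\fr^a\cZ\subset\cZ$ are $G$-stable. As $G$ acts
transitively, they are subbundles, with fibers $\fr^aZ_x$. Put
$\cZ^a=\fr^a\cZ/\fr^{a+1}\cZ$. By Lemma \ref{loewy}(a),
$$
\gr\cZ=\cZ^0\oplus\cdots\oplus\cZ^n .
$$
This is a family of graded left $\Lambda$-modules. Its dual is a family
of graded right modules, with $(\cZ^a)^*$ in degree $-a$. Let
$Q_\bullet$ be the degree zero part of the normalized bar complex of
this pair, taken relative to the semisimple algebra $\Lambda_0$.
Explicitly,
$$
Q_j=\bigoplus_{0\le a_0<\cdots<a_j\le n}
(\cZ^{a_j})^*\boxtimes_{\Lambda_0}
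\bigl(\Lambda_{a_j-a_{j-1}}\otimes_{\Lambda_0}\cdots
\otimes_{\Lambda_0}\Lambda_{a_1-a_0}\otimes_{\Lambda_0}\cZ^{a_0}\bigr).
$$
The differential is the alternating sum of the maps which multiply two
adjacent factors. The complex is $G$-equivariant, and $Q_j=0$ for $j>n$.
The pairings of $(\cZ^a)^*$ with $\cZ^a$ give an equivariant surjection
$\varepsilon:Q_0\to\OO_\Delta$, which vanishes on the image of $Q_1$.

\subsubsection{\bf Lemma}\label{terms}
{\em The terms $Q_j$ have the form required in Theorem \ref{main}(a),
for the group $G\tw$, and they satisfy the bounds of Theorem
\ref{main}(b).}

\pf
Consider the multiplicity bundles and the multiplicity spaces
$$
E^a_i=L_i^*\otimes_{\Lambda_0}\cZ^a,\qquad
V^d_{ii'}=L_i^*\otimes_{\Lambda_0}\Lambda_d\otimes_{\Lambda_0}L_{i'} .
$$
The group $G$ acts on them diagonally. The Lie algebra $\fg$ acts on
each tensor factor through $\Lambda_0$, by commutators in the case of
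$\Lambda_d$. So its diagonal action is zero, and $G$ acts through
$G\tw$. Since $\Lambda_0=\prod_i\End(L_i)$, the bundle $Q_j$ is the sum
of the bundles
$$
(E^{a_j}_{i_j})^*\boxtimes
\bigl(V^{a_j-a_{j-1}}_{i_ji_{j-1}}\otimes\cdots\otimes
V^{a_1-a_0}_{i_1i_0}\otimes E^{a_0}_{i_0}\bigr)
$$
over $0\le a_0<\cdots<a_j\le n$ and $i_0,\dots,i_j\in I$. The number of
summands is bounded.

The sum of the ranks of the $E_i^a$ is the length of $Z(\mu)$. The sum
over $d$ of $\dim V^d_{ii'}$ is the multiplicity of $L_i$ in the
projective cover of $L_{i'}$. Both are bounded by Lemma \ref{loewy}(b).
Finally, the $T$-weights of $\uu$, of the $L_i$ and of
$\uu\otimes_{\uu(\fp)}S$ have norm at most $Cp$ for a bounded constant
$C$. Passing from $T$ to $T\tw$ divides weights by $p$. So the
$T\tw$-weights of $V^d_{ii'}$ and of the fiber of $E_i^a$ are bounded.
\epf

\subsubsection{\bf Lemma}\label{fibers}
{\em Let $x,y$ be closed points of $\PP\tw$. There is a tight grading of
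$\sA$ for which $Z_x$ and $Z_y$ are graded modules generated in degree
zero. For these gradings,
$$
H_j\bigl(Q_\bullet|_{(y,x)}\bigr)^*\cong\Ext^j_\sA(Z_x,Z_y)_0 .
$$
Here the right hand side is the degree zero part of
$\Ext^j_\uu(Z_x,Z_y)$.}

\pf
Any two parabolic subgroups contain a common maximal torus. So there is
a maximal torus $T'\subset G$ fixing both $x$ and $y$. Each of the pairs
$(T',x)$ and $(T',y)$ is conjugate under $G$ to the pair formed by $T$
and the base point. By Lemma \ref{grading}(a) we can choose a
$T'$-stable tight grading. By Lemma \ref{grading}(b) both modules then
have gradings generated in degree zero.

These gradings identify the triple $(\Lambda,\gr Z_x,\gr Z_y)$ with
$(\sA,Z_x,Z_y)$. So the fiber of $Q_\bullet$ is the degree zero part of
the normalized bar complex for $Z_y^*\otimes^{\mathrm L}_\sA Z_x$. The
dual complex computes $\Ext_\sA^\bullet(Z_x,Z_y)_0$.
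\epf

\subsection{Proof of Theorem \ref{main} in large characteristic}
\label{proofp}

In view of Lemma \ref{terms}, it remains to show that
$\varepsilon:Q_\bullet\to\OO_\Delta$ is a quasi-isomorphism.

\subsubsection{Acyclicity}\label{acyclic}
By Lemma \ref{fibers} and Proposition \ref{points}(a), the fiber of
$Q_\bullet$ at a point outside the diagonal is exact. Hence $Q_\bullet$
is exact outside the diagonal. It is a complex of vector bundles in
homological degrees $0,\dots,n$ on a smooth variety, and the diagonal
has codimension $n$. The acyclicity lemma of Peskine and Szpiro
\cite{PS} shows that $H_j(Q_\bullet)=0$ for $j>0$. So $Q_\bullet$ is a
resolution of $\cH=H_0(Q_\bullet)$.

Fix a point $x$, write $Z=Z_x$, and choose gradings as in Lemma
\ref{fibers} with $y=x$. The fiber of $\cH$ at $(x,x)$ is dual to
$\End(Z)_0=\kk$. So the stalk of $\cH$ is $R/\mathfrak a$, where
$(R,\fm)$ is the local ring at $(x,x)$ and $\mathfrak a$ is an ideal of
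height $n$. By Lemma \ref{fibers} and Krull's height theorem,
$$
\dim\Ext^1_\sA(Z,Z)_0=\dim\Tor_1^R(R/\mathfrak a,\kk)
=\dim\mathfrak a/\fm\mathfrak a\ \ge\ n .
$$
The whole space $\Ext^1_\sA(Z,Z)$ has dimension $n$ by Proposition
\ref{points}(b). We conclude that
\begin{equation}\label{degreezero}
\Ext^1_\sA(Z,Z)=\Ext^1_\sA(Z,Z)_0 .
\end{equation}

\subsubsection{The graded family separates tangent vectors}\label{tangent}
Let $\xi\in T_x\PP\tw$ be nonzero, and view it as a map from
$\Spec\kk[\epsilon]$, where $\epsilon^2=0$. Let $\widetilde Z=\xi^*\cZ$.
We claim that $\gr\widetilde Z=\xi^*\gr\cZ$ is a nontrivial deformation
of the graded module $Z$.

The submodules $\fr^a\widetilde Z$ are direct summands over
$\kk[\epsilon]$, and they reduce to $Z_{\ge a}$. So there is a
$\kk[\epsilon]$-linear isomorphism $\widetilde Z\cong Z[\epsilon]$ which
is the identity modulo $\epsilon$ and takes $\fr^a\widetilde Z$ to
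$Z_{\ge a}[\epsilon]$. An element $b\in\sA$ then acts by
$b+\epsilon\,c(b)$ for a cocycle $c:\sA\to\End_\kk(Z)$. Because the
filtration is respected, we have
$$
c=\sum_{d\ge0}c_d,\qquad c_d(\sA_i)\,Z_a\subset Z_{a+i+d}.
$$
The deformation $\gr\widetilde Z$ is given by the cocycle $c_0$. By
\eqref{degreezero}, the classes of $c$ and $c_0$ are equal. The class of
$c$ is nonzero by Proposition \ref{points}(b). This proves the claim.

\subsubsection{End of the proof}
Let $\cH_x$ be the restriction of $\cH$ to $\{x\}\times\PP\tw$. It is a
cyclic module supported at $x$. For $\xi$ as above, the
$\kk[\epsilon]$-dual of $\xi^*\cH_x$ is the module of degree zero maps
$$
\Hom_{\Lambda[\epsilon]}(\gr\widetilde Z,\,Z[\epsilon])_0 .
$$
Suppose that $\xi$ is tangent to the scheme-theoretic support of
$\cH_x$. Then $\xi^*\cH_x$ is free of rank one, so the identity of $Z$
lifts to a map $\gr\widetilde Z\to Z[\epsilon]$. This map is an
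isomorphism, which contradicts \ref{tangent}. Thus the support of
$\cH_x$ has zero tangent space, and $\cH_x=\OO_x$.

The sheaf $\OO_\Delta$ is flat over the first factor. So the kernel of
the surjection $\cH\to\OO_\Delta$ restricts to zero on each
$\{x\}\times\PP\tw$. By Nakayama's lemma this kernel vanishes.
\epf

\subsubsection{Example}
Let $G=SL_2$ and $P=B$, so that $\mu=0$. Then
$\cZ=\OO\oplus\OO(1)^{p-1}$. The layer $\cZ^0$ is the trivial module
tensored with $\OO$, and $\cZ^1$ is the simple module of dimension $p-1$
tensored with $\OO(1)$. The multiplicity space in $\Lambda_1$ which
joins these two modules has dimension two. We obtain
$$
0\to\bigl(\OO(-1)\boxtimes\OO\bigr)^{2}\to
(\OO\boxtimes\OO)\oplus\bigl(\OO(-1)\boxtimes\OO(1)\bigr)
\to\OO_\Delta\to0 .
$$
This is the resolution attached to the Kronecker quiver.

\section{\bf Characteristic zero and the Rouquier dimension}

The bounds in Theorem \ref{main}(b) place the resolutions for all large
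$p$ in one family of finite type over $\ZZ$. This gives the theorem in
characteristic zero. The applications then follow by the usual
arguments.

\subsection{Proof of Theorem \ref{main} in characteristic zero}
\label{proof0}

Let $T\subset B\subset P\subset G$ now be the split group schemes over
$\ZZ$. For each large $p$ choose a resolution over
$\overline{\mathbb F}_p$ as in Theorem \ref{main}(b). After passing to
an infinite set $\Pi$ of primes, we may assume that the sets $\Sigma_j$
and the $T$-characters of the fibers of all $A_s,B_s$ do not depend on
$p$.

\subsubsection{The bundles}
Fix a $T$-module which is free of finite rank over $\ZZ$, and consider
its extensions to a $B$-module. The matrix coefficients of the unipotent
radical lie in finitely many $T$-weight spaces of its coordinate ring,
and these weight spaces have finite rank. So the extensions are
parametrized by an affine scheme of finite type over $\ZZ$. Let $Y$ be
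the product of these schemes for all the $A_s$ and $B_s$. It carries
families of $G$-equivariant vector bundles on $G/B$. Each $p\in\Pi$
gives a point $y_p\in Y$, at which these families specialize to the
pull-backs of our bundles under $\pi:G/B\to\PP$.

Replace $Y$ by a reduced irreducible component of the closure of
$\{y_p\}$ which dominates $\Spec\ZZ$. Every nonempty open subset of $Y$
then contains $y_p$ for infinitely many $p$. For each of our families
$\cF$ we shrink $Y$ so that the sheaves $\mathrm R^i\pi_*\cF$ are flat
over $Y$ and commute with base change. At a dense set of points of $Y$,
the sheaf $\pi_*\cF$ is locally free and $\pi^*\pi_*\cF\to\cF$ is an
isomorphism. These conditions are constructible, so after shrinking
again they hold over all of $Y$. We now have families of equivariant
bundles $A_s,B_s$ on $\PP$, and hence families $Q_j$ on $\PP\times\PP$,
which specialize to the given ones at the points $y_p$.

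\subsubsection{The differentials}
Shrink $Y$ so that the spaces $\Hom(Q_j,Q_{j-1})$ and
$\Hom(Q_0,\OO_\Delta)$ form vector bundles on $Y$ compatible with base
change. In the total space of their direct sum, the $G$-equivariant
complexes form a closed subscheme. The exact complexes form a
constructible subset of it \cite[9.4]{EGA}. This subset has points in
infinitely many characteristics. By Chevalley's theorem its image in
$\Spec\ZZ$ contains the generic point. So it has a point over
$\overline{\mathbb Q}$. Extending scalars gives the required resolution
over any algebraically closed field of characteristic zero.
\epf

\subsection{Applications}

\subsubsection{\bf Corollary}\label{orlov}
{\em (a) Under the assumptions of Theorem \ref{main},
$\Rdim\PP=\dim\PP$.

(b) Let $X$ be a variety over a field $K$ of characteristic zero which
becomes isomorphic to some $G/P$ over $\overline K$. Then
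$\Rdim X=\dim X$.}

\pf
In both cases the lower bound is Rouquier's \cite[Section 7]{Ro}.

(a) Let $\cG$ be the direct sum of all the $A_s$. For $\cF\in\Db(\PP)$
we have $\cF\cong\mathrm R\!\pr_{1*}(\OO_\Delta\otimes^{\mathrm L}\pr_2^*\cF)$.
So $\cF$ is built with $n$ cones from the $n+1$ objects
$$
\bigoplus_{s\in\Sigma_j}A_s\otimes\mathrm R\Gamma(B_s\otimes\cF)[j],
\qquad 0\le j\le n .
$$
Each of them is a finite sum of shifts of direct summands of $\cG$.
Hence $\Rdim\PP\le n$.

(b) The resolution is defined over a finite extension $K'$ of $K$. So
the argument in (a) applies to $X_{K'}$. Let $f:X_{K'}\to X$ be the
projection. Every $\cF\in\Db(X)$ is a direct summand of $f_*f^*\cF$.
Therefore the generator $f_*\cG$ gives $\Rdim X\le\dim X$.
\epf

The next statement is an analog of the syzygy theorems for products of
projective spaces \cite{BES} and for toric varieties \cite{HHL}. The
bundles $A_s$ take the place of line bundles.

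\subsubsection{\bf Corollary}\label{syzygy}
{\em Under the assumptions of Theorem \ref{main}, let $\cF$ be a
coherent sheaf on $\PP$ and let $\mathcal L$ be an ample line bundle.
For $m\gg0$ the sheaf $\cF\otimes\mathcal L^m$ has a resolution of
length at most $\dim\PP$, whose $j$-th term is
$$
\bigoplus_{s\in\Sigma_j}A_s\otimes
H^0(\PP,B_s\otimes\cF\otimes\mathcal L^m).
$$}

\pf
All terms of the sequence in Theorem \ref{main}(a) are flat over the
second factor. So it stays exact after tensoring with
$\pr_2^*(\cF\otimes\mathcal L^m)$. For $m\gg0$, Serre's vanishing
theorem shows that the resulting terms have no higher direct images
under $\pr_1$. It remains to apply $\pr_{1*}$.
\epf

\subsubsection{Remark}
The length in Theorem \ref{main} is optimal, since $\OO_\Delta$ has
projective dimension $n$. The two numbers compared in \ref{acyclic} have
different origins: the codimension of the diagonal is geometric, while
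the length of $Q_\bullet$ is governed by the Loewy length of $Z(\mu)$.
They match because $\mu$ has singularity exactly $W_J$. Translation from
$0$ to $\mu$ removes $r$ Loewy layers, and the projection $G/B\to G/P$
removes $r$ dimensions.

\end{document}
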